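\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\od}{o_\delta}

\begin{document}
\title[Counting closed orbits]{Counting closed orbits of expansive flows with specification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every topologically mixing expansive flow with the weak specification property and entropy $h>0$, we prove that the number of closed orbits of period at most $t$ is asymptotic to $e^{ht}/ht$. This turns multiplicative bounds going back to R.~Bowen into the formula of G.~A.~Margulis. No smoothness, local product structure or Markov coding is assumed.

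We also show that an expansive homeomorphism with specification has asymptotically $e^{hn}$ points of period $n$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Expansive flows with specification}

Let $g=(g^t)_{t\in\R}$ be a continuous flow on a compact metric space $(X,d)$. For an interval $J\subset\R$ put
\[
d_J(x,y):=\sup_{t\in J}d(g^tx,g^ty),\qquad B_J(x,\delta):=\{y:d_J(x,y)\le\delta\}.
\]

The flow is \textbf{expansive} (\cite{BoWa}) if for every $a>0$ there is $\varepsilon>0$ with the following property. If $s:\R\to\R$ is continuous, $s(0)=0$, and $d(g^tx,g^{s(t)}y)\le\varepsilon$ for all $t$, then $y=g^ux$ for some $|u|\le a$.

It has \textbf{weak specification} (\cite{ClTh1}) if for every $\delta>0$ there is $\tau<\infty$ with the following property. For any $x_1,\dots,x_n\in X$ and $t_1,\dots,t_n\ge0$ there are $z\in X$ and times $a_1,\dots,a_n$ such that
\[
d_{[0,t_i]}(g^{a_i}z,x_i)\le\delta,\qquad 0\le a_{i+1}-a_i-t_i\le\tau .
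\]

It is \textbf{topologically mixing} if for nonempty open sets $U,V$ we have $V\cap g^{-t}U\ne\emptyset$ for all large $t$. Bowen's specification property (\cite{Bow1}), in which the transition times can be prescribed, implies both weak specification and topological mixing.

Examples of expansive flows with weak specification are transitive Anosov flows, basic sets of Axiom~A flows, and geodesic flows of non-elementary compact locally CAT($-1$) spaces (\cite{CLT}). Every expansive factor of a flow with weak specification is another example.

\subsection{Reasons to study these flows}

\subsubsection{The hypotheses of Bowen's theory}
Expansivity and specification are the two properties from which Bowen derived the uniqueness of the measure of maximal entropy, the equidistribution of periodic orbits, and the order of magnitude of their number. The precise asymptotic formula has been missing from this list. It is natural to ask whether it needs more structure.

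\subsubsection{Beyond local product structure}
The class is much larger than that of hyperbolic flows. Already among subshifts there are uncountably many with specification, and only countably many of finite type. In general, the past of one point and the future of a nearby point need not belong to a common orbit, and an almost closed orbit segment need not be close to a closed orbit of almost the same length.

\subsection{Statement of the result}

Let $h$ be the topological entropy of $g$. Let $P_t$ be the number of closed orbits whose least period is at most $t$. We will show (Theorem~\ref{thm:main}): \emph{if $g$ is expansive, has weak specification, is topologically mixing and has $h>0$, then}
\[
P_t\sim\frac{e^{ht}}{ht},
\]
where $\sim$ means that the quotient tends to $1$ as $t\to\infty$. Mixing cannot be omitted, as suspensions with constant roof show. The counterpart for homeomorphisms is Theorem~\ref{thm:homeo}.

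\section{History}

\subsection{Margulis' asymptotics}

Margulis proved the asymptotic formula for mixing Anosov flows (\cite{Mar}). He counted the components of the intersection of a flow box with its image, using the mixing and the product structure of the measure of maximal entropy. W.~Parry and M.~Pollicott extended the formula to weakly mixing Axiom~A flows by means of zeta functions (\cite{PaPo}). Pollicott carried the symbolic method over to Smale flows (\cite{Pol}). All these systems have local product structure at every point.

\subsection{Beyond uniform hyperbolicity}

R.~Gunesch (\cite{Gun}) adapted the flow box method to rank one manifolds of nonpositive curvature, building on G.~Knieper's measure of maximal entropy (\cite{Kni1}). The formula has since been obtained for rank one CAT(0) spaces by R.~Ricks (\cite{Ric}), for surfaces without conjugate points by V.~Climenhaga, Knieper and K.~War (\cite{CKW}), and for rank one manifolds without focal points by W.~Wu (\cite{Wu}); see also \cite{Kni2}. In these works the product structure comes from a boundary at infinity.

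For smooth systems in low dimension one can use Pesin theory instead. See the lower bound of Y.~Lima and O.~Sarig (\cite{LiSa}) and the prime orbit theorem of G.~Liao and Y.~Tong for surface diffeomorphisms (\cite{LiTo}).

\subsection{Bowen's multiplicative bounds}

For an expansive homeomorphism $f$ with specification, Bowen (\cite{Bow2}; see also \cite{KaHa}) showed that
\[
\frac1C\le\frac{\#\operatorname{Fix}(f^n)}{e^{hn}}\le C
\]
for large $n$. For flows his method (\cite{Bow1}, and E.~Franco \cite{Fra}) gives bounds of the form $C^{-1}\le tP_te^{-ht}\le C$. The method has been developed much further by Climenhaga and D.~J.~Thompson (\cite{ClTh1}, \cite{ClTh2}). However, every use of specification costs a transition time, and with it a constant factor.

For subshifts more is known. A.~Bertrand (\cite{Ber}) showed that specification produces a synchronizing word, and Climenhaga (\cite{Cli}) built a strongly positively recurrent tower, to which renewal theory applies. For general expansive systems with specification, whether the constant $C$ can be removed has, to our knowledge, remained open. We show that it can.

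\begin{remark}[The method and its sources]
We follow the strategy of \cite{Gun}. Product structure is needed only in one small regular box. Inside the box, mixing does the counting, and equidistribution of closed orbits turns the local count into the global one.

Here no such box is given, so we have to make one. This is done by a Baire argument (Lemma~\ref{lem:baire}), which is a metric version of Bertrand's argument. Our box need not have interior points, and we have no conditional measures with which to compute the size of an intersection component. We therefore cut closed orbits at the box and reconnect the pieces. This shows that the normalized counting function is asymptotically multiplicative, and that forces its limit to be $1$. The argument gives no error term.
\end{remark}

\section{Geometry and dynamics of expansive flows}

Until Section~\ref{sec:homeo}, the flow $g$ is expansive, has weak specification, is topologically mixing, and has $h>0$.

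\subsection{Review of expansivity}

Expansivity implies that $h<\infty$ and that fixed points are isolated in $X$ (\cite{BoWa}). By mixing there are no fixed points. So we can fix $T_0\in(0,1)$ such that all closed orbits have least period greater than $T_0$. Put
\[
\omega(a):=\sup\{d(x,g^ux):x\in X,\ |u|\le a\}.
\]

We work at a small scale $\delta>0$. The symbol $\od$ denotes any quantity whose absolute value is bounded by a function of $\delta$ alone which tends to $0$ as $\delta\to0$. By compactness,
\begin{equation}\label{eq:thin0}
d(x,g^ux)=\od\ \text{ and }\ |u|\le T_0\quad\Longrightarrow\quad u=\od .
\end{equation}
By this and expansivity we can choose $\alpha=\alpha(\delta)\ge\delta$, with $\alpha=\od$, such that
\begin{align}
d(x,g^ux)\le10\delta,\ |u|\le T_0\quad&\Longrightarrow\quad|u|\le\alpha,\label{eq:thin}\\
d_\R(x,y)\le10\delta\quad&\Longrightarrow\quad y=g^ux\text{ for some }|u|\le\alpha.\label{eq:exp}
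\end{align}
Again by compactness, for every $\eta>0$ there is $k$ such that
\begin{equation}\label{eq:window}
d_{[-k,k]}(x,y)\le10\delta\quad\Longrightarrow\quad d(x,g^uy)<\eta\text{ for some }|u|\le\alpha .
\end{equation}

\subsection{Itineraries}

\begin{defn}
A \textbf{template} of length $\ell=\ell(c)\ge1$ is a map $c:[0,\ell]\to X$, not necessarily continuous. An \textbf{itinerary} is a sequence $(c_i)_{i\in\mathbb Z}$ of templates. A point $x$ \textbf{$\kappa$-follows} it with \textbf{marks} $b_i\in\R$ if for all $i$
\[
|b_{i+1}-b_i-\ell(c_i)|\le\kappa,\qquad d(g^{b_i+v}x,c_i(v))\le\kappa\quad(v\in[0,\ell(c_i)]).
\]
We also allow finite itineraries $c_0,\dots,c_N$ with marks $b_1,\dots,b_N$. Then $c_0$ is defined on $(-\infty,0]$ and is read from the mark $b_1$, and $c_N$ is defined on $[0,\infty)$ and is read from the mark $b_N$.
\end{defn}

\begin{lemma}[An itinerary determines the orbit]\label{lem:unique}
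There is a function $e(\kappa)$, tending to $0$ as $\kappa\to0$, such that the following holds for small $\kappa$. If $x$ and $x'$ both $\kappa$-follow one itinerary, with marks $b_i$ and $b_i'$, then $x'=g^ux$ for some $u$ with
\[
|u+b_i'-b_i|\le e(\kappa)\quad\text{for all }i .
\]
\end{lemma}

\begin{proof}
Let $s$ be piecewise affine with $s(b_i)=b_i'$, and with slope one on the unbounded pieces if there are any. Then $d(g^tx,g^{s(t)}x')\le2\kappa+2\omega(3\kappa)$ for all $t$. Applying expansivity at each time $t$ gives
\[
g^{s(t)}x'=g^{t+u(t)}x,\qquad|u(t)|\le e(\kappa)<T_0/2 .
\]
The number $u(t)$ is unique, and hence continuous in $t$. Put $u:=u(0)-s(0)$, so that $x'=g^ux$. The function $s(t)+u-t-u(t)$ is continuous, vanishes at $0$, and takes values in the stabilizer of $x$, which is discrete. So it vanishes identically. Now take $t=b_i$.
\end{proof}

\subsection{An important measure}

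We use the following known result (\cite{Fra}, \cite{ClTh1}; for this formulation see also \cite{CLT}).

\begin{thm}\label{thm:gibbs}
An expansive flow with weak specification has a unique measure of maximal entropy $\mu$. It is ergodic and has the Gibbs property: there is $\delta_0>0$ such that for each $\delta\in(0,\delta_0]$ there is $C$ with
\[
C^{-1}e^{-h|J|}\le\mu(B_J(x,\delta))\le Ce^{-h|J|}
\]
for all $x\in X$ and all compact intervals $J$.
\end{thm}

In particular $\mu$ has full support. We call a set $\delta$-separated if its points have mutual distances greater than $\delta$. Taking maximal separated sets gives two consequences, with constants depending only on $\delta$.
\begin{itemize}
\item[(G1)] A Borel set $Y$ contains at least $C^{-1}\mu(Y)e^{h|J|}$ points that are $\delta$-separated for $d_J$.
\item[(G2)] If $B_J(p,\delta)\subset D$ for all $p\in Y$, then a subset of $Y$ that is $2\delta$-separated for $d_J$ has at most $C\mu(D)e^{h|J|}$ points. So $Y$ is covered by that many balls $B_J(\cdot,2\delta)$.
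\end{itemize}

\subsection{Links}

Fix a small $\delta$. By weak specification and a passage to the limit, there is $\tau$ such that for all $x,y\in X$ some $(z,s)\in X\times[1,\tau]$ satisfies
\begin{equation}\label{eq:link}
d_{(-\infty,0]}(z,x)\le\delta,\qquad d_{[0,\infty)}(g^sz,y)\le\delta .
\end{equation}
Specification does not say what the orbit of $z$ does during the transition, nor how long the transition takes. On an open set of pairs both can be fixed.

\begin{lemma}[A common transition]\label{lem:baire}
There are a compact set $K\subset X\times[1,\tau]$, a point $(z_0,s_0)\in K$, points $x_0,y_0\in X$ and $r_0>0$ such that:
\begin{enumerate}
\item $|s-s_0|\le\delta$ and $d_{[0,\tau]}(z,z_0)\le\delta$ for all $(z,s)\in K$;
\item if $d(x,x_0)\le r_0$ and $d(y,y_0)\le r_0$, then \eqref{eq:link} has a solution in $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $X\times[1,\tau]$ by finitely many compact sets $K$ which are small enough for (1). For each of them, the pairs $(x,y)$ for which \eqref{eq:link} has a solution in $K$ form a closed set. These finitely many closed sets cover $X\times X$, so one of them has an interior point $(x_0,y_0)$.
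\end{proof}

\begin{defn}
A solution $(z,s)\in K$ of \eqref{eq:link} is a \textbf{link} from $x$ to $y$. For $0<r\le r_0$ let $U_r$ and $V_r$ be the closed balls of radius $r$ around $x_0$ and $y_0$. Put
\[
R_r:=\{z:\ (z,s)\text{ is a link from $x$ to $y$ for some }s,\ x\in U_r,\ y\in V_r\}.
\]
For $y\in V_r$ define $c_y:[0,\infty)\to X$ by
\[
c_y(v):=g^vz_0\quad(v<s_0),\qquad c_y(v):=g^{v-s_0}y\quad(v\ge s_0).
\]
An \textbf{$r$-passage} is a pair $(y,t)$ with $y\in V_r$ and $g^ty\in U_r$. Its template is the restriction of $c_y$ to $[0,s_0+t]$.
\end{defn}

The sets $R_r$ are compact and increase with $r$, and $R_r=\bigcap_{r'>r}R_{r'}$ for $r<r_0$. Points of $R_r$ are within $\delta$ of $z_0$, and points of $U_r$ are within $2\delta$ of $z_0$. If $(z,s)$ is a link to $y$, then
\begin{equation}\label{eq:linkerror}
d(g^vz,c_y(v))\le\delta+2\omega(\alpha)\qquad(v\ge0).
\end{equation}

\subsection{Gluing passages}

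Each link perturbs the whole orbit built so far. The point of the next lemma is that these perturbations do not add up. Put
\[
\kappa:=10(\alpha+\omega(2\alpha))=\od .
\]

\begin{lemma}[Gluing]\label{lem:glue}
Let $0<r<r'\le r_0$. There is $L=L(r,r')$ with the following property. Let $x\in U_r$ and $y\in V_r$. Let $(y_i,t_i)$, $1\le i<N$, be $r$-passages with $t_i\ge L$ and with templates $c_i$. Put $c_0(v):=g^vx$ for $v\le0$, and $c_N:=c_y$.

Then some point $\kappa$-follows $c_0,\dots,c_N$, and all its marked points lie in $R_{r'}$. Moreover, the first marked point comes from a link from $x$, and the last one from a link to $y$.
\end{lemma}

\begin{proof}
Take $L\ge1$ larger than the number $k$ in \eqref{eq:window} for $\eta=r'-r$. We use induction on $N$. For $N=1$ take a link from $x$ to $y$. Now let $N\ge2$. For each $j\in\{1,\dots,N\}$ we build an orbit whose $j$-th mark is created last.

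If $j=1$, put $x^*:=x$. Otherwise apply the inductive hypothesis to $x$, the first $j-2$ passages, and $y_{j-1}$. Let $(z^-,s^-)$ be the resulting link to $y_{j-1}$. By \eqref{eq:window} there is $|u|\le\alpha$ with
\[
x^*:=g^{s^-+t_{j-1}+u}z^-\in U_{r'} .
\]
If $j=N$, put $y^*:=y$. Otherwise apply the inductive hypothesis to $g^{t_j}y_j$, the passages after the $j$-th, and $y$. Let $z^+$ be the first marked point. By \eqref{eq:window} there is $|u'|\le\alpha$ with
\[
y^*:=g^{u'-t_j}z^+\in V_{r'} .
\]
Let $(z_j,s_j)$ be a link from $x^*$ to $y^*$. Then $z_j\in R_{r'}$.

Give the orbit of $z_j$ the marks inherited from the orbits of $x^*$ and $y^*$, and a $j$-th mark at $z_j$. All its marked points are within $2\delta$ of $z_0$. The two templates $c_{j-1}$ and $c_j$ next to the new mark are compared with this orbit through at most two links and through time shifts of size at most $2\alpha$. By \eqref{eq:link} and \eqref{eq:linkerror}, they are followed with error at most
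\begin{equation}\label{eq:adjacent}
2\delta+5\omega(2\alpha),
\end{equation}
and their lengths, when finite, are matched up to $2\alpha$. This estimate does not involve the inductive error $\kappa$. The other templates are followed with error at most $\kappa+\delta$. Hence $z_j$ $2\kappa$-follows the itinerary.

By Lemma~\ref{lem:unique} the points $z_1,\dots,z_N$ lie on one orbit. On this orbit the $i$-th marks of the $N$ constructions differ by at most $2e(2\kappa)\le T_0$. By \eqref{eq:thin} they then differ by at most $\alpha$.

Let the $j$-th mark $b_j$ be the position of $z_j$. For $2\le j\le N$, read $c_{j-1}$ from the $j$-th construction. Moving its initial mark to $b_{j-1}$ adds at most $\omega(\alpha)$ to \eqref{eq:adjacent} and at most $\alpha$ to the error in length. Read $c_0$ from $z_1$ and $c_N$ from $z_N$. All errors are now at most $\kappa$.
\end{proof}

\begin{corollary}[Closing]\label{cor:close}
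Let $c_1,\dots,c_j$ be templates of $r$-passages with $t_i\ge L(r,r')$. Then there are $q\in X$ and $T=\sum_i\ell(c_i)+\od$ with $g^Tq=q$, such that $q$ $\od$-follows the periodic repetition of $c_1,\dots,c_j$. The marks satisfy $b_{i+j}=b_i+T$, and all marked points lie in $R_{r'}$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:glue} to longer and longer portions of the periodic itinerary, put a central mark at time $0$, and pass to a limit. We get a point $q$ that $\kappa$-follows the whole itinerary, with marks $b_i$ and with marked points in $R_{r'}$. It also follows the itinerary with the marks $b_{i+j}$. By Lemma~\ref{lem:unique} there is $T$ with $g^Tq=q$ and $|b_{i+j}-b_i-T|\le e(\kappa)$ for all $i$. Keep $b_1,\dots,b_j$ and repeat them with period $T$.
\end{proof}

\section{The measure of maximal entropy}

\subsection{Proof of weak mixing}

\begin{thm}\label{thm:wm}
The measure $\mu$ is weakly mixing. Hence $\mu^{\otimes j}$ is ergodic for the diagonal flow on $X^j$, for every $j$.
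\end{thm}

\begin{proof}
Suppose that $|f|=1$ and $f\circ g^t=e^{i\lambda t}f$ with $\lambda\neq0$, on an invariant set of full measure. Take $\delta$ very small compared with $\delta_0$ and $1/|\lambda|$, and put $r:=r_0/2$. Choose sets $U^*\subset U_r$ and $V^*\subset V_r$ of positive measure on which $f$ is within $1/10$ of unit complex numbers $\zeta$ and $\zeta'$, respectively. By topological mixing there are $r$-passages $(y_1,t)$ for all large $t$. Fix one with $t\ge L(r,r_0)$ and
\[
e^{i\lambda(t+2s_0)}\zeta=-\zeta' .
\]

Let $Y$ be a compact set of measure close to $1$ on which $f$ is continuous. Then $f$ is also continuous on the compact set $g^{[-1,1]}Y$. By (G1), for each $n$ we find $ce^{2hn}$ points $x\in U^*\cap g^nY$ that are $\delta_0$-separated for $d_{[-2n,0]}$. Likewise we find $ce^{2hn}$ points $y\in V^*\cap g^{-n}Y$ that are $\delta_0$-separated for $d_{[0,2n]}$. For each pair $(x,y)$, Lemma~\ref{lem:glue} with $N=2$ gives a point $z$ and a time $b=t+2s_0+\od$ with
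\[
d_{(-\infty,0]}(z,x)\le\delta,\qquad d_{[0,\infty)}(g^bz,y)\le\delta .
\]

The balls $B_{[-2n,\,t+2s_0+2n+1]}(z,\delta)$ for different pairs are disjoint. By the Gibbs property their total measure is at least some $c'>0$, which depends neither on $n$ nor on $Y$. Choose $Y$ with $\mu(X\setminus Y)<c'/2$. Then one of the balls contains a point $z'$ with $g^{-n}z'\in Y$ and $g^{t+2s_0+n}z'\in Y$.

Let $n$ be large. By \eqref{eq:window} there are $|u|,|u'|\le\alpha$ such that $g^{-n+u}z'$ is as close as we like to $g^{-n}x$, and $g^{b+n+u'}z'$ is as close as we like to $g^ny$. All four points lie in $g^{[-1,1]}Y$. So
\[
|e^{i\lambda u}f(z')-f(x)|\le\tfrac1{10},\qquad|e^{i\lambda(b+u')}f(z')-f(y)|\le\tfrac1{10}.
\]
Therefore $2=|e^{i\lambda(t+2s_0)}\zeta-\zeta'|\le\frac25+|\lambda|\od$, which is false.
\end{proof}

\subsection{An upper bound for closed orbits}

\begin{defn}
A \textbf{loop} is a pair $(p,T)$ with $T>0$ and $g^Tp=p$. For a closed orbit $\gamma$ let $\ell(\gamma)$ be its least period, and let $\operatorname{Leb}_\gamma$ be the time measure on $\gamma$, of mass $\ell(\gamma)$. On the set of loops define
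\[
\Pi:=\sum_\gamma\sum_{n\ge1}\operatorname{Leb}_\gamma\otimes\operatorname{Dirac}_{n\ell(\gamma)},\qquad dm:=e^{-hT}d\Pi .
\]
Let $A$ be the image of $m$ under $(p,T)\mapsto T$.
\end{defn}

Both $\Pi$ and $m$ are invariant under $(p,T)\mapsto(g^up,T)$. Our goal is to show that the translates of $A$ converge to Lebesgue measure.

\begin{lemma}\label{lem:dom}
There is $\delta_1\in(0,\delta_0]$ with the following property. Let $T_1\ge1$, and let $J_1,\dots,J_j$ be disjoint compact intervals inside an interval of length $T_1$. Then for all $x_1,\dots,x_j\in X$,
\[
m\{(p,T):T\in[T_1,T_1+1],\ d_{J_i}(p,x_i)\le\delta_1\text{ for all }i\}\le C_je^{-h\sum_i|J_i|}.
\]
In particular ($j=0$), $A([T_1,T_1+1])\le C_0$.
\end{lemma}

\begin{proof}
By invariance we may assume $J_i\subset[0,T_1]$. Apply (G2), with $D=X$, to each of the remaining subintervals of $[0,T_1+1]$. This covers our set by at most $Ce^{h(T_1-\sum|J_i|)}$ sets, in each of which $T$ varies by at most $\delta_1$ and $p$ varies by at most $2\delta_1$ for $d_{[0,T_1+1]}$.

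Two loops $(p,T)$ and $(p',T')$ in one such set $2\delta_1$-follow the same periodic itinerary, with marks $iT$ and $iT'$. If $\delta_1$ is small, Lemma~\ref{lem:unique} gives $T=T'$ and $p'=g^up$ with $|u|\le T_0$. So each set has $\Pi$-measure at most $2T_0$.
\end{proof}

From now on $10\delta\le\delta_1$.

\subsection{Proof of joint equidistribution}

\begin{thm}[Distant points of a loop are independent]\label{thm:equi}
Fix $j\ge1$. Let times $0=b_1<\dots<b_j<T_1$ vary along a sequence in which all $b_{i+1}-b_i$ and $T_1-b_j$ tend to infinity. Let $I\subset[T_1,T_1+2]$ be an interval, which may also vary. Let $\nu$ be the image of $m|_{\{T\in I\}}$ under $(p,T)\mapsto(g^{b_1}p,\dots,g^{b_j}p)$. Then
\[
\nu-A(I)\,\mu^{\otimes j}\longrightarrow0\quad\text{weakly}.
\]
\end{thm}

\begin{proof}
The masses $A(I)$ are bounded. Let $\nu_\infty$ be a weak limit point of the measures $\nu$. It is invariant under the diagonal flow, and we must show that it is a multiple of $\mu^{\otimes j}$.

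Let $Y\subset X^j$ be compact, and give $X^j$ the metric $\max_id_{[-k,k]}(x_i,y_i)$. Let $Y_k$ be the closed $\delta_1$-neighborhood of $Y$ in this metric. By the Gibbs property, a maximal $(\delta_1/2)$-separated subset of $Y$ has at most $Ce^{2jhk}\mu^{\otimes j}(Y_k)$ points. The open balls of radius $\delta_1$ around these points cover $Y$. By Lemma~\ref{lem:dom}, each of them has $\nu$-measure at most $Ce^{-2jhk}$ once we are far enough along the sequence. Hence
\[
\nu_\infty(Y)\le C\mu^{\otimes j}(Y_k),
\]
with $C$ independent of $k$. By expansivity, $\bigcap_kY_k$ lies in the orbit of $Y$ under the coordinatewise action of $\R^j$.

Let $G$ be the set of points that are generic for $\mu^{\otimes j}$ under the diagonal flow. It has full measure by Theorem~\ref{thm:wm}. It is invariant under $\R^j$, since this action commutes with the diagonal flow and preserves $\mu^{\otimes j}$. So $\nu_\infty(Y)=0$ for every compact $Y$ disjoint from $G$. An invariant measure that is concentrated on $G$ is a multiple of $\mu^{\otimes j}$.
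\end{proof}

\begin{defn}
A \textbf{$j$-marked loop} is a loop $(p,T)$ together with times $0=b_1<\dots<b_j<b_{j+1}=T$. Its \textbf{arcs} are the pairs $(g^{b_i}p,t_i)$, where $t_i:=b_{i+1}-b_i$. Put
\[
d\Pi_j:=d\Pi\,db_2\cdots db_j,\qquad dm_j:=e^{-hT}d\Pi_j .
\]
For a tuple $\mathbf I=(I_1,\dots,I_j)$ of intervals put
\begin{equation}\label{eq:calA}
\cA(\mathbf I):=m_j\{t_i\in I_i\text{ for all }i\}=\int(\mathbf 1_{I_1}*\dots*\mathbf 1_{I_j})(T)\,dA(T).
\end{equation}
\end{defn}

We will use only $j=2$ and $j=4$, with intervals of length at most $2$. The symbol $o_t$ denotes a quantity that tends to $0$ when all the intervals $I_i$ move to $+\infty$ and all other parameters stay fixed. Apply Theorem~\ref{thm:equi} for fixed $t_1,\dots,t_{j-1}$ and integrate. For open $O\subset X$ and closed $F\subset X$ this gives
\begin{align}
m_j\{t_i\in I_i,\ g^{b_i}p\in O\text{ for all }i\}&\ge\mu(O)^j\cA(\mathbf I)-o_t,\label{eq:open}\\
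m_j\{t_i\in I_i,\ g^{b_i}p\in F\text{ for all }i\}&\le\mu(F)^j\cA(\mathbf I)+o_t.\label{eq:closed}
\end{align}

\section{Counting closed orbits}

\subsection{The flow box}

Fix $W\in(0,1]$. Then fix $w$ with $0<w<\min(W,T_0)/10$. Then take $\delta$ so small that all the quantities $\od$ below are much smaller than $w$ and $\delta_0$.

\begin{defn}
For $0<r\le r_0$, the \textbf{flow box} and its \textbf{flux} are
\[
F_r:=g^{[-w,w]}R_r,\qquad\rho_r:=\frac{\mu(F_r)}{2w}.
\]
\end{defn}

The sets $F_r$ are compact, and $r\mapsto\rho_r$ is nondecreasing and continuous from the right. Fix radii $0<r_1<r_2<r_3\le r_0$.

Call two templates \textbf{close} if their lengths differ by at most $\kappa_1$ and they are within $\kappa_1$ of each other on their common domain. The number $\kappa_1=\od$ is chosen in the proof of Proposition~\ref{prop:upper}. Among the templates of $r_2$-passages with $t\ge L(r_2,r_3)$, choose a maximal family $\cS$ in which no two members are close. For an interval $I$ put
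\[
\sigma(I):=\sum_{c\in\cS,\ \ell(c)\in I}e^{-h\ell(c)} .
\]
The members of $\cS$ play the role of the intersection components in \cite{Mar} and \cite{Gun}.

Below, $\mathbf I$ is a tuple of intervals of length $W$. We write $\mathbf I^+$ and $\mathbf I^-$ for the tuples obtained by enlarging and shrinking each interval by $3w$ at both ends.

\subsection{From passages to closed orbits}

\begin{prop}\label{prop:upper}
We have
\[
\prod_{i=1}^j\sigma(I_i)\le(1+\od)\,\rho_{r_3}^j\,\cA(\mathbf I^+)+o_t .
\]
\end{prop}

\begin{proof}
Let $c_1,\dots,c_j\in\cS$ with $\ell(c_i)\in I_i$. Corollary~\ref{cor:close} gives a loop $(q,T)$ with marks $\beta_1,\dots,\beta_j$ whose points lie in $R_{r_3}$. Move each mark independently by at most $w$, and use the first mark as base point. This gives a set of $j$-marked loops of $\Pi_j$-measure $(2w)^j$. Their marked points lie in $F_{r_3}$, their arc lengths lie in the intervals of $\mathbf I^+$, and $T=\sum\ell(c_i)+\od$.

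Suppose that the sets belonging to two tuples meet. Then both tuples are followed by the same closed orbit, and corresponding marks differ by at most $2w$. The marked points lie in $R_{r_3}$, so by \eqref{eq:thin} the marks differ by at most $\alpha$. Hence corresponding templates agree up to an error $\od$, both in length and in position. We take $\kappa_1$ to be a bound for this error. Then the two tuples are equal.

So the sets are disjoint, and \eqref{eq:closed} gives
\[
e^{-\od}(2w)^j\prod_i\sigma(I_i)\le\mu(F_{r_3})^j\cA(\mathbf I^+)+o_t .\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:positive}
We have $\rho_r>0$ for all $r\in(0,r_0]$, and $\limsup_{t\to\infty}A([t,t+4])>0$.
\end{corollary}

\begin{proof}
Since $\mu$ is ergodic and has full support, there is $c>0$ with $\mu(V_{r_2}\cap g^{-t}U_{r_2})\ge c$ for arbitrarily large $t$. By (G1), for such $t$ there are $c'e^{ht}$ passages $(y,t)$ whose initial points are $\delta_0$-separated for $d_{[0,t]}$. Their templates are close to pairwise different members of $\cS$. Hence $\sigma(I)$ is bounded below for a sequence of intervals $I$ of length $W$ moving to infinity. Now apply Proposition~\ref{prop:upper} with $\mathbf I=(I,I)$, and recall that $r_3$ was arbitrary.
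\end{proof}

\subsection{Bounds on error terms}

For the opposite inequality we must cut closed orbits into passages. The box may have empty interior, so closed orbits are only known to pass near it. We show that for most of them this is enough.

\begin{defn}
An arc $(p,t)$ is \textbf{regular} if there are $|u|,|u'|\le w+\alpha$ and a template $c$ of an $r_2$-passage such that
\[
|t+u'-u-\ell(c)|\le\kappa_2,\qquad d(g^{u+v}p,c(v))\le\kappa_2\quad(v\in[0,\ell(c)]).
\]
The number $\kappa_2=\od$ is chosen in the next proof.
\end{defn}

\begin{thm}[Few arcs are irregular]\label{thm:regular}
For every $\eta>0$ there is an open set $O\supset F_{r_1}$ such that, whenever $t$ and $T_1-t$ are large enough,
\[
m\{(p,T):T\in[T_1,T_1+1],\ p\in O,\ g^tp\in O,\ (p,t)\text{ is not regular}\}\le\eta .
\]
\end{thm}

\begin{proof}
Let $k_0$ be the number given by \eqref{eq:window} for the distance $r_2-r_1$. Put $F^+:=g^{[-\alpha,\alpha]}F_{r_1}$. Let $O^+\supset F^+$ be open and put $D:=O^+\setminus F^+$. Since $F^+$ is compact, $\mu(D)$ can be made as small as we wish. By \eqref{eq:exp} and compactness there are an open set $O\supset F_{r_1}$ and a number $k$ such that
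\begin{equation}\label{eq:O}
p\in O,\quad d_{[-k,k]}(p,z)\le10\delta\quad\Longrightarrow\quad z\in O^+ .
\end{equation}
Now let $p\in O$ and $g^tp\in O$, with $t$ large.

\emph{Step 1: the beginning of the arc.} Call $p$ bad of the first kind if $B_{[-k,t+k]}(p,\delta)$ misses $F^+$. By \eqref{eq:O} this ball then lies in $D$. By (G2), the bad points of the first kind are covered by $C\mu(D)e^{h(t+2k)}$ balls $B_{[-k,t+k]}(\cdot,2\delta)$. By Lemma~\ref{lem:dom} the loops based at such points have $m$-measure at most $C\mu(D)$.

For any other $p$, choose $z$ in the ball and $|u|\le w+\alpha$ with $g^uz\in R_{r_1}$. So $(g^uz,s)$ is a link to some $y\in V_{r_1}$. Put $\tilde y:=g^{-s-u}y$. Then $0\le s+u\le\tau+1$ and
\begin{equation}\label{eq:ytilde}
d_{[s+u,\,t+k]}(\tilde y,p)\le2\delta .
\end{equation}

\emph{Step 2: the end of the arc.} Put $J:=[-k_0,t+k]$. By \eqref{eq:ytilde} and \eqref{eq:O}, we have $g^tB_J(\tilde y,\delta)\subset O^+$. Call $p$ bad of the second kind if this set misses $F^+$, so that $B_J(\tilde y,\delta)\subset g^{-t}D$.

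Suppose that some bad points of the second kind are $6\delta$-separated for $d_{[\tau+1,t+k]}$. By \eqref{eq:ytilde} their points $\tilde y$ are $2\delta$-separated for $d_J$. By (G2) there are at most $C\mu(D)e^{h(t+k+k_0)}$ of them. So that many balls $B_{[\tau+1,t+k]}(\cdot,6\delta)$ cover all bad points of the second kind. By Lemma~\ref{lem:dom} the loops based at such points have $m$-measure at most
\[
C\mu(D)e^{h(k_0+\tau+1)}.
\]
The constants in both steps are independent of $O^+$ and $k$. So we can choose $O^+$ such that the two bounds add up to at most $\eta$.

\emph{Step 3: the remaining arcs are regular.} If $p$ is not bad, there are $y'\in B_J(\tilde y,\delta)$ and $|u'|\le w+\alpha$ with $g^{t+u'}y'\in R_{r_1}$. This point comes from a link from some $x\in U_{r_1}$. Put $\tilde x:=g^{-t-u'}x$. Then
\[
d_{[-k_0,\,t+u']}(\tilde x,\tilde y)\le2\delta .
\]
We have $g^{s+u}\tilde y=y\in V_{r_1}$. By the choice of $k_0$ there is $|v|\le\alpha$ with $g^{s+u+v}\tilde x\in V_{r_2}$. The orbit segment from this point to $x$ is an $r_2$-passage.

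From time $u$ to time $u+s_0$, the orbit of $p$ is $2\delta$-close to the orbit segment of $z_0$. From time $s+u$ to time $t+u'$ it is $4\delta$-close to the orbit of $\tilde x$. So it agrees with the template of this passage up to an error $\od$, in length and in position. We take $\kappa_2$ to be a bound for this error.
\end{proof}

\subsection{From closed orbits to passages}

\begin{prop}\label{prop:lower}
We have
\[
\prod_{i=1}^j\sigma(I_i)\ge\Bigl(1-\frac{\od}{w}\Bigr)\rho_{r_1}^j\,\cA(\mathbf I^-)-o_t .
\]
\end{prop}

\begin{proof}
Let $\eta>0$, and take $O$ from Theorem~\ref{thm:regular}. Consider the $j$-marked loops whose arc lengths lie in the intervals of $\mathbf I^-$, whose marked points lie in $O$, and whose arcs are all regular. As $j\ge2$, the complement of each arc in its loop is long, so Theorem~\ref{thm:regular} applies to each arc. Together with \eqref{eq:open}, it shows that these marked loops have $m_j$-measure at least
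\begin{equation}\label{eq:manyregular}
\mu(F_{r_1})^j\cA(\mathbf I^-)-j\eta-o_t .
\end{equation}

Take one of them. Regularity gives a template for each arc. Replace it by a close member $c_i$ of $\cS$. Then $\ell(c_i)\in I_i$. At each mark we have two time shifts: the shift $u'$ of the arc ending there and the shift $u$ of the arc beginning there. Every template begins at $z_0$ and ends within $2\delta$ of $z_0$. So $u-u'=\od$ by \eqref{eq:thin0}. It follows that the loop $\od$-follows the periodic repetition of $c_1,\dots,c_j$, with marks within $w+\alpha$ of the given ones. In particular $T=\sum\ell(c_i)+\od$.

By Lemma~\ref{lem:unique}, all marked loops that lead to the same tuple $(c_1,\dots,c_j)$ lie on the same closed orbit and have the same $T$. Moreover, each of their marks is confined to an interval of length $2w+\od$. Hence they have $m_j$-measure at most
\[
(2w+\od)^je^{\od}\prod_ie^{-h\ell(c_i)} .
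\]
Sum over all tuples and compare with \eqref{eq:manyregular}. The claim follows, since $\eta$ is arbitrary and $\sigma$ does not depend on it.
\end{proof}

\subsection{Asymptotic multiplicativity}

Let $k_j$ be the $j$-fold convolution of $W^{-1}\mathbf 1_{[0,W]}$ with itself. Put
\[
a_j(t):=\int k_j(T-t)\,dA(T).
\]
By Lemma~\ref{lem:dom}, the functions $a_2$ and $a_4$ are bounded and Lipschitz on $[1,\infty)$. They depend on $W$, but not on $w$, $\delta$ or the flow box.

\begin{prop}\label{prop:mult}
As $t,t'\to\infty$, we have $a_2(t)\,a_2(t')-a_4(t+t')\to0$.
\end{prop}

\begin{proof}
By \eqref{eq:calA} and Lemma~\ref{lem:dom}, $\cA(\mathbf I)$ is bounded and $|\cA(\mathbf I^\pm)-\cA(\mathbf I)|\le Cw$, where $C$ does not depend on $w$ or $\delta$. Let $\eta>0$. Choose first $w$ small, and then $\delta$ so small that $\od/w$ is small. Fix $r_1<r_0$; then $\rho_{r_1}>0$ by Corollary~\ref{cor:positive}. Finally choose $r_3>r_1$ with $\rho_{r_3}/\rho_{r_1}$ close to $1$. With these choices, Propositions~\ref{prop:upper} and \ref{prop:lower} give
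\[
\Bigl|\cA(\mathbf I)-\prod_{i=1}^j\frac{\sigma(I_i)}{\rho_{r_1}}\Bigr|\le\eta+o_t\qquad(j=2,4).
\]
The same $\sigma$ and $\rho_{r_1}$ occur for both values of $j$. Therefore
\[
|\cA(I_1,I_2)\,\cA(I_3,I_4)-\cA(I_1,I_2,I_3,I_4)|\le C\eta+o_t .
\]
The left side does not depend on our choices, so it is $o_t$. Now take $I_1=I_2=[t/2,t/2+W]$ and $I_3=I_4=[t'/2,t'/2+W]$, and divide by $W^4$.
\end{proof}

\begin{thm}[Periods in short intervals]\label{thm:local}
For every continuous $f:\R\to\R$ with compact support,
\[
\int f(T-t)\,dA(T)\longrightarrow\int f(u)\,du\qquad(t\to\infty).
\]
\end{thm}

\begin{proof}
We first show that $a_2(t)\to1$ for each $W$. Let $t_n\to\infty$. After passing to a subsequence, $a_2(t_n+\cdot)\to\phi$ and $a_4(2t_n+\cdot)\to\psi$ locally uniformly. Proposition~\ref{prop:mult} gives $\phi(u)\phi(v)=\psi(u+v)$. Hence $\phi(u)\phi(v)=\phi(0)\phi(u+v)$. Since $\phi$ is continuous, nonnegative and bounded on $\R$, it is constant.

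So $a_2(t+u)-a_2(t)\to0$ locally uniformly in $u$. Since $a_4(t)=\int k_2(u)a_2(t+u)\,du$, we get $a_4(t)-a_2(t)\to0$. Thus
\begin{equation}\label{eq:mult}
a_2(t)\,a_2(t')-a_2(t+t')\longrightarrow0\qquad(t,t'\to\infty).
\end{equation}

Let $M:=\limsup a_2$. It is finite, and it is positive by Corollary~\ref{cor:positive}. Taking $t=t'$ in \eqref{eq:mult} gives $M^2=M$, so $M=1$. Given a large $t$, choose a large $t'$ for which $a_2(t+t')$ is close to $1$. Since $a_2(t')$ is at most slightly larger than $1$, \eqref{eq:mult} shows that $a_2(t)$ is at least almost $1$. So $a_2(t)\to1$.

It follows that
\[
\int(f*k_2)(T-t)\,dA(T)=\int f(u)\,a_2(t+u)\,du\longrightarrow\int f(u)\,du .
\]
As $W\to0$, the functions $f*k_2$ converge uniformly to $f$, with supports in a fixed compact set. The bound on $A$ in Lemma~\ref{lem:dom} finishes the proof.
\end{proof}

\subsection{Proof of the main result}

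\begin{thm}[Precise asymptotics for closed orbits]\label{thm:main}
Let $g$ be a continuous flow on a compact metric space which is expansive, has weak specification, is topologically mixing, and has topological entropy $h>0$. Then the number $P_t$ of closed orbits of least period at most $t$ satisfies
\[
P_t\sim\frac{e^{ht}}{ht}\qquad(t\to\infty).
\]
\end{thm}

\begin{proof}
By Theorem~\ref{thm:local} and the bound on $A$,
\[
N(t):=\sum_{\gamma,\,n:\ n\ell(\gamma)\le t}\ell(\gamma)=\int_0^te^{hT}\,dA(T)\sim\frac{e^{ht}}h .
\]
The terms with $n\ge2$ contribute at most $(t/T_0)N(t/2)=O(te^{ht/2})$. Hence
\[
S(t):=\sum_{\ell(\gamma)\le t}\ell(\gamma)\sim\frac{e^{ht}}h .
\]
For $0<\theta<1$, separating the orbits with $\ell(\gamma)\le\theta t$ gives
\[
\frac{S(t)}t\le P_t\le\frac{S(\theta t)}{T_0}+\frac{S(t)}{\theta t}.
\]
Divide by $e^{ht}/ht$, let $t\to\infty$, and then let $\theta\to1$.
\end{proof}

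\subsection{Homeomorphisms}\label{sec:homeo}

\begin{thm}\label{thm:homeo}
Let $f$ be an expansive homeomorphism of a compact metric space, with Bowen's specification property and topological entropy $h$. Then
\[
\#\operatorname{Fix}(f^n)\sim e^{hn}\qquad(n\to\infty).
\]
\end{thm}

\begin{proof}
Use the same argument with integer times. Here the Gibbs property and weak mixing of the measure of maximal entropy are classical (\cite{Bow2}, \cite[Chapter~20]{KaHa}). Time errors smaller than $1$ vanish. So Lemma~\ref{lem:unique} is just expansivity, and we can take $\alpha=w=0$, $\kappa=10\delta$ and $F_r=R_r$.

Lebesgue measure in time becomes counting measure, so that $A(\{n\})=a(n):=e^{-hn}\#\operatorname{Fix}(f^n)$. The intervals $I_i$ become single integers $n_i$, with $\mathbf I^\pm=\mathbf I$ and $\cA(\mathbf I)=a(n_1+\dots+n_j)$. The factors $2w$ and $2w+\od$, which measure the freedom of a mark, become $1$. In particular $\rho_r=\mu(R_r)$.

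Propositions~\ref{prop:upper} and \ref{prop:lower} then read
\[
\mu(R_{r_1})^j\,a\Bigl(\sum n_i\Bigr)-o_t\le\prod_{i=1}^j\sigma(\{n_i\})\le\mu(R_{r_3})^j\,a\Bigl(\sum n_i\Bigr)+o_t .
\]
As in Proposition~\ref{prop:mult}, this gives $a(n)a(n')-a(n+n')\to0$. As in Corollary~\ref{cor:positive}, $\limsup a>0$. The argument following \eqref{eq:mult} now shows that $a(n)\to1$.
\end{proof}

\end{document}
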